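# Periods of residual forms on spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split semisimple group over a number field, and let $X=H\backslash G$ be an affine spherical variety with a Hamiltonian dual $\check M$. We compute the $H$-periods of the square-integrable residues of the spherical Borel Eisenstein series, which are indexed by the distinguished nilpotent orbits of the dual group. Whenever both sides are defined, the period is a sum, over the fixed points on a Slodowy slice of $\check M$, of products of zeta values times spherical functions on $X$. For these forms, this proves the number field version of the non-tempered conjecture of Ben-Zvi, Sakellaridis and Venkatesh. As an application, we prove that their Gross–Prasad periods on $\mathrm{SO}_n\times \mathrm{SO}_{n+1}$ are non-zero exactly for relevant pairs of Arthur parameters, as predicted by Gan, Gross and Prasad.

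## 1. Introduction

### 1.1. The problem

Let $G$ be a split semisimple group over a number field $F$, and let $X=H\backslash G$ be an affine spherical variety. In [Sa13], Sakellaridis computed the unramified spherical functions on $X$. He found in them a quotient of $L$-values which should govern the integrals of automorphic forms over $[H]=H(F)\backslash H(\mathbb A)$. He confirmed this for the most continuous part of the period of a pseudo-Eisenstein series induced from a Borel subgroup [Sa13, Theorem 10.0.2]. The terms of smaller dimension, and with them the periods of the discrete spectrum, were left undetermined.

Ben-Zvi, Sakellaridis and Venkatesh later interpreted this quotient in terms of a Hamiltonian variety $\check M$ for the dual group $\check G$. Their non-tempered conjecture [BZSV, Conjecture 14.3.5] predicts the period of a discrete automorphic form. It should be a sum, over the fixed points of the Arthur parameter on a Slodowy slice of $\check M$, of square roots of the $L$-values of the tangent spaces. The conjecture is formulated for unramified data over function fields, and it generalizes the non-tempered conjecture of Gan, Gross and Prasad [GGP20].

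We prove its number field version for the spherical residual representations attached to the trivial character of the Borel subgroup. The proof is uniform in $G$, $X$ and the Arthur parameter, and it gives the period of every translate of the spherical vector.

### 1.2. The formula

Let $\xi(s)=\xi(1-s)$ be the completed zeta function of $F$, and put $\Xi(s)=s(s-1)\xi(s)$. Let $E(\lambda)$ be the spherical Borel Eisenstein series. We view the roots $\alpha\in\check\Phi$ of $\check G$ as functions of $\lambda$. The function
$$E_0(\lambda)=E(\lambda)\prod_{\alpha>0}(\alpha^2-1)\,\xi(1+\alpha)$$
is entire and invariant under the Weyl group $W$ [DHO, §3].

Let $(\mathsf e,\mathsf h,\mathsf f)$ be an $\mathfrak{sl}_2$-triple in $\check{\mathfrak g}$ with $c=\mathsf h/2$ dominant. Assume that $\mathsf e$ is *distinguished*, i.e. that the centralizer $Z_{\mathsf e}$ of the triple is finite. Then $\check{\mathfrak g}=\bigoplus_j \mathrm{Sym}^{2j}$ for a multiset of positive integers $j$. Put
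$$\phi_{\mathsf e}=n_{\mathsf e}^{-1}E_0(c),\qquad n_{\mathsf e}=(-1)^{|\check\Phi^+|+\sum j}\prod_j (j+1)\,\Xi(1)\cdots\Xi(j).$$
These forms are a basis of the discrete part of the spherical spectrum generated by $E(\lambda)$ [DHO, KO22]; see also [Mi13]. For regular $\mathsf e$ we have $\phi_{\mathsf e}=1$.

The dual variety $\check M$ (§1.5) has a grading, for which the symplectic form and the moment map $\mu$ have degree one. The slice
$$\check M_{\mathsf e}=\mu^{-1}(\mathsf e+\check{\mathfrak g}^{\mathsf f})$$
is smooth, and stable under the one-parameter group generated by $\deg-\,c$. Let $\mathcal F_{\mathsf e}\subset\mu^{-1}(\mathsf e)$ be its set of fixed points. At an isolated fixed point $m$, the weights of $T_m\check M_{\mathsf e}$ come in pairs $\{\ell,1-\ell\}$ with $\ell\ne0,1$. We set
$$L(m)=\prod_{\{\ell,1-\ell\}}\xi(\ell).$$
The point $m$ also determines a parameter $\lambda(m)$ (§7.1), and hence a normalized spherical function $\Omega_{\lambda(m)}$ on $H(\mathbb A)\backslash G(\mathbb A)$ (§3.2). Almost all of its Euler factors are the functions computed in [Sa13].

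A period is defined only if certain exponents are avoided. Let $\mathcal E_{\mathsf e}$ be the set of $c'\in Wc$ such that the $1$-eigenspace of $c'$ on the positive nilradical $\check{\mathfrak n}$ contains a conjugate of $\mathsf e$. The weights in $\mathfrak g$ of a maximal split torus of $H$ cut its real Lie algebra into cones. Take a cocharacter generating a ray of this fan. Let $\tau$ be its dominant conjugate in $G$, and let
$$b=\tfrac12(\text{sum of its positive weights on }\mathfrak g)-(\text{sum of its positive weights on }\mathfrak h).$$
Let $\mathcal R$ be the finite set of pairs $(\tau,b)$ so obtained. We call $\mathsf e$ *convergent* if $\langle c',\tau\rangle>b$ for all $c'\in\mathcal E_{\mathsf e}$ and $(\tau,b)\in\mathcal R$. We call it *non-critical* if $\langle c',\tau\rangle\ne b$ for all of them.

**1.2.1. Theorem** (cf. §7.3). *Let $X$ and $\check M$ satisfy the assumptions of §1.5. There is a constant $\kappa_X\neq0$, depending only on $X$ and the Haar measures, with the following property. For every non-critical distinguished $\mathsf e$ such that $\mathcal F_{\mathsf e}$ is finite, and for every $g\in G(\mathbb A)$,*
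$$\int_{[H]}\phi_{\mathsf e}(hg)\,dh=\kappa_X\sum_{m\in\mathcal F_{\mathsf e}}L(m)\,\Omega_{\lambda(m)}(g).\tag{1.1}$$
*The integral converges absolutely if $\mathsf e$ is convergent. Otherwise it is regularized as in §4.2.*

In particular, the period vanishes on the whole representation when there are no fixed points. We do not evaluate $\kappa_X$, which is the same for all $\mathsf e$. For regular $\mathsf e$ and semisimple $H$, the left side is the volume of $[H]$, so (1.1) extends the volume formula of [La66] to non-constant forms. In the group case it gives $\Vert\phi_{\mathsf e}\Vert^2=\mathrm{const}\cdot|Z_{\mathsf e}|\prod_j\xi(j+1)$; compare the spectral measures of [DHO, KO22].

### 1.3. The Gross–Prasad period

**1.3.1. Theorem** (cf. §8). *Let $G=\mathrm{SO}_n\times\mathrm{SO}_{n+1}$ and $H=\mathrm{SO}_n$ be split, with $n\ge3$. For every distinguished $\mathsf e$, the periods of the translates of $\phi_{\mathsf e}$ converge absolutely. One of them is non-zero if and only if the pair of Arthur parameters is relevant. In that case*
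$$\int_{[H]}\phi_{\mathsf e}(hg)\,dh=\kappa_X\,2^k\prod_{i\ge2}\xi(i)^{n_i}\cdot\Omega_c(g).$$
*Here $k$ is the number of Jordan blocks of the symplectic component of $\mathsf e$. The exponent $n_i$ is the multiplicity of $i-\frac12$ as an eigenvalue of $c$ on the tensor product of the standard representations, minus the multiplicity of $i$ on $\check{\mathfrak g}$.*

### 1.4. Earlier work and the method

Periods of residues have mostly been computed one family at a time, by truncation or by theta correspondence; see for instance [PWZ21, FGO24, HK26]. Sums over fixed points were obtained for certain Eisenstein series on $\mathrm{GL}_n$ in [LX25].

The closest results are due to Boisseau. He treats the non-tempered Rankin–Selberg periods on $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, with arbitrary cuspidal support, in [Bo25, Bo26a]. In [Bo26b] he relates local distinction of unramified representations to fixed points on Slodowy slices, under essentially our assumptions. For the local Gross–Prasad problem see [CCW26].

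We compute the period of a pseudo-Eisenstein series in two ways. The first formula uses all the Borel orbits, but only through the supports of their contributions. The second involves the open orbit alone. It rests on a global form of the Casselman–Shalika device of [Sa13, §4]: certain spherical wave packets can be built from a section of small support at one place. We compare the asymptotics of the two formulas by means of Jeffrey–Kirwan residues. A lemma of Kempf, applied to two different moment maps, removes the unwanted terms on both sides.

Reading off a period from such asymptotics goes back to Rankin and Selberg; see [Za81]. Separating the zeta factors from a rational model is the idea of [DHO, KO22], and the model is that of [HO97].

### 1.5. Assumptions and notation

Fix a Borel subgroup $B=AU$ and a standard maximal compact subgroup $K\subset G(\mathbb A)$. Let $\Lambda$ be the cocharacter lattice of $A$, let $\mathfrak a=\Lambda\otimes\mathbb R$, and let $\mathfrak a^+$ be the closed dominant chamber. Then $\mathfrak a^*_{\mathbb C}$ is the Cartan subalgebra of $\check{\mathfrak g}$. We view $y\in\mathfrak a$ and $e^y$ as functions on it. The Killing form identifies $\check{\mathfrak g}$ with its dual, and sends $\lambda\in\mathfrak a^*$ to $\lambda^\flat\in\mathfrak a$. Lebesgue measures are normalized by the lattices, and $d\lambda$ is the dual measure. The symbol $\int_{\gg0}$ means that $\Re\lambda$ is fixed deep in the dominant chamber.

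Let $\log:G(\mathbb A)\to\mathfrak a$ be the Iwasawa map, and put $f_\lambda(g)=e^{\langle\lambda+\rho,\log g\rangle}$. Thus $E(\lambda,g)=\sum_{B(F)\backslash G(F)}f_\lambda(\gamma g)$.

A holomorphic function on a tube is *tame* if it is $O(e^{\epsilon|\Im\lambda|^2})$ for every $\epsilon>0$, locally uniformly in $\Re\lambda$. We write $\mathcal A$ for the space of entire functions which are $O(e^{-\epsilon|\Im\lambda|^2})$ in the same sense, for some $\epsilon>0$.

We assume that $H$ is reductive, that $HB$ is open, that $H_1=H\cap B$ is connected, and that the reflections of type $T$ in the sense of [Sa13, §2.2] are split. Let $x_0$ be the base point of $X$. Let $\mathfrak a_X^*$ be the span of the highest weights of $F[X]$, and $\mathcal C\subset\mathfrak a_X^*$ the interior of the cone they generate. Put
$$\mathfrak b=\rho+\mathfrak a_X^*=\rho_{(X)}+\mathfrak a_X^*,\qquad\rho_{(X)}\perp\mathfrak a_X^*.$$
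A positive root $\alpha$ is either positive on $\mathcal C$, or a positive constant on $\mathfrak b$. A product $\prod'$ omits the constant ones.

The little Weyl group $W_X\subset W$ preserves $\mathfrak b$. Since $X$ is affine, the cone of colors, which is dual to $\mathcal C$, meets the valuation cone only at $0$ [Kn91, §6]. The valuation cone is a fundamental domain for $W_X$. Hence the convex hull of $W_X\mathcal C$ is $\mathfrak a_X^*$.

For $\lambda\in\mathfrak b_{\mathbb C}$ put
$$J(\lambda,g)=\int_{H_1(\mathbb A)\backslash H(\mathbb A)}f_\lambda(hg)\,dh=\prod_vJ_v(\lambda,g_v),$$
where the groups of integral points have volume one at almost all places. The local integrals converge for $\Re\lambda\in\rho+\mathcal C$.

**1.5.1. Definition.** Let $\check G_X\subset\check G$ be a connected reductive subgroup centralizing $\rho_{(X)}$, with Cartan subalgebra $\mathfrak a^*_{X,\mathbb C}$ and Weyl group $W_X$. Let $V$ be a representation of $\check G_X$ graded by $\frac12\mathbb Z_{>0}$. Grade $\check M=\check G\times^{\check G_X}V$ by $t\cdot[g,v]=[gt^{\rho_{(X)}},t\cdot v]$. We call $\check M$ a *dual* of $X$ if the following hold.

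- **(D1)** $\check M$ is Hamiltonian, with symplectic form and moment map of degree one.
- **(D2)** The multiset $\Theta$ of non-zero weights $\theta$ of $V$, taken with their degrees $r_\theta$, is $\Theta^+\sqcup-\Theta^+$, where $\Theta^+$ is positive on $\mathcal C$. The zero weight occurs only in integral degrees.
- **(D3)** For almost all $v$,
$$J_v(\lambda,1)=\mathcal L_v:=\beta_v\,{\prod_{\alpha>0}}'\frac{\zeta_v(\alpha)}{\zeta_v(1+\alpha)},\qquad\beta_v:=\frac{\prod_{\theta\in\Theta^+}\zeta_v(\theta+r_\theta)}{\prod_{\gamma>0}\zeta_v(\gamma)},$$
and $\sum_{u\in W_X}\beta_v^{-1}\circ u$ is a non-zero constant.

Here $\gamma\in\check\Phi_X$ denotes a root of $\check G_X$, and $\gamma>0$ means that it is positive on $\mathcal C$. We view $\gamma$ and $\theta$ as functions on $\mathfrak b$ vanishing at $\rho_{(X)}$. Each $\gamma$ is then the restriction of a root of $\check G$.

*We assume that $X$ has a dual.* Condition (D3) is the conclusion of [Sa13, Theorem 7.2.1], with the weights there being those of $V$. The existence of $\check M$ is presupposed by the conjecture; compare [BZSV, Proposition 9.3.3] and [Bo26b, Assumptions 1.9, 1.11]. It is known in the examples of Part 3.

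# Part 1. Two formulas for the period

## 2. Borel orbits

### 2.1. Stabilizers

For $\eta\in G$ let $H_\eta=H\cap\eta^{-1}B\eta$, and let $Y_\eta$ be the $B$-orbit of $x_0\eta^{-1}$. Let $\mathfrak s_\eta\subset\mathfrak a$ be spanned by the cocharacters of the image of $\eta H_\eta\eta^{-1}$ in $A$.

**2.1.1. Lemma.** *Every $H_\eta$ is connected, and $B(F)\backslash G(F)/H(F)$ is finite.*

*Proof.* We use descending induction on $\dim Y_\eta$. If $Y_\eta$ is not open, then it is not open in $Y_\eta P$ for some parabolic $P\supset B$ of semisimple rank one. The group $H\cap\eta^{-1}P\eta$ acts on $B\backslash P=\mathbb P^1$ with an open orbit, whose stabilizer is connected by induction. So this group is connected. It therefore fixes the point corresponding to $Y_\eta$, and equals $H_\eta$.

For rational $\eta$, the group $H_\eta$ is split solvable. By Hilbert's Theorem 90, $Y_\eta(F)$ is a single $B(F)$-orbit. There are finitely many geometric orbits. ∎

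### 2.2. Supports

For $\psi\in\mathcal A$, the function $\check\psi(y)=\int\psi\, e^{y}\,d\lambda$ does not depend on the vertical contour, and it decays faster than any exponential. Put
$$\mathrm{Eis}(\psi)(g)=\int_{\gg0}\psi(\lambda)E(\lambda,g)\,d\lambda=\sum_{B(F)\backslash G(F)}\check\psi(\log\gamma g)f_0(\gamma g).$$
Fix $g\in G(\mathbb A)$. Unfolding gives
$$\mathcal P(\psi):=\int_{[H]}\mathrm{Eis}(\psi)(hg)\,dh=\sum_\eta\int_{\mathfrak a}\check\psi\;d\mathsf m_\eta.\tag{2.1}$$
Here $\eta$ runs over the double cosets. The positive measure $\mathsf m_\eta$ is the image of $f_0(\eta hg)\,dh$ under the map $H_\eta(F)\backslash H(\mathbb A)\to\mathfrak a$, $h\mapsto\log\eta hg$.

**2.2.1. Lemma.**

1. *The $\mathsf m_\eta$-measure of the unit ball around $y$ is $O(e^{C|y|})$ for some $C$.*
2. *Translation by $y\in\mathfrak s_\eta$ multiplies $\mathsf m_\eta$ by $e^{b_\eta(y)}$, for a linear form $b_\eta$. The cone $\mathfrak s_\eta\cap\mathfrak a^+$ is generated by elements $\tau$ with $(\tau,b_\eta(\tau))\in\mathcal R$.*
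3. *There are finitely many linear forms $\chi_i$, bounded above on the support of $\mathsf m_\eta$, such that $\{y\in\mathfrak a^+:\chi_i(y)\le0\ \forall i\}=\mathfrak s_\eta\cap\mathfrak a^+$.*

*Proof.* (1) Moving $g$ in a compact neighborhood changes $\log\eta hg$ by a bounded amount, so we may average over $g$. The averaged measure is dominated by the image of $f_0\vartheta\,dg$ on $B(F)\backslash G(\mathbb A)$. Here $\vartheta(g)=\sum_{x\in X(F)}\Phi(xg)$, with $\Phi$ bounded and compactly supported. Since $X$ is closed in a representation of $G$, the function $\vartheta$ has moderate growth.

(2) Integrating first over $H_\eta$ gives the equivariance, with $b_\eta$ equal to $\rho$ minus the sum of the weights on $\operatorname{Lie}H_\eta$.

Put $H'=\eta H\eta^{-1}$. After changing $\eta$ by an element of $U(F)$, a maximal torus $S$ of $H'\cap B$ lies in $A$. Take a maximal split torus of $H'$ containing $S$, and consider those of its weights in $\mathfrak g$ which are trivial on $S$. Their common kernel is central in $Z_G(S)$, so it lies in $A$ and has identity component $S$. Hence $\mathfrak s_\eta\cap\mathfrak a^+$ is a cone of the fan of §1.2. For $\tau$ in this cone, the weights on $\operatorname{Lie}(H'\cap B)$ are non-negative and include all the positive weights on $\mathfrak h'$. So $b_\eta(\tau)=b$.

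(3) Let $p\in F[\overline{Y_\eta}]$ be a $B$-eigenfunction of weight $\chi$. Write $\eta hg=b_1k$ with $b_1\in B(\mathbb A)$ and $k\in K$. Then $x_0\eta^{-1}b_1=x_0gk^{-1}$ lies in a compact set. So the idele norm $|p(x_0\eta^{-1}b_1)|=e^{\chi(\log b_1)}$ is bounded. Also, $\chi$ vanishes on $\mathfrak s_\eta$.

Choose finitely many $A$-eigenfunctions generating $F[\overline{Y_\eta}]$. The $B$-module spanned by each contains a $B$-eigenfunction, whose weight $\chi_i$ exceeds the original weight by a sum of positive roots.

Let $y\in\Lambda$ be dominant, with all $\chi_i(y)\le0$. Then all weights of $y$ on $F[\overline{Y_\eta}]$ are non-positive. So $x_\infty=\lim_{t\to\infty}x\,y(t)$ exists in $X$ for $x\in Y_\eta$. Let $U_y\subset U$ be the subgroup on whose Lie algebra $y$ has positive weights. The orbit $x_\infty U_y$ is closed, since $X$ is affine. It lies in the attracting cell of $x_\infty$ and has the same tangent space, so it equals that cell. Therefore $x_\infty\in xU\subset Y_\eta$. Since $y$ fixes $x_\infty$, we get $y\in\mathfrak s_\eta$. ∎

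**2.2.2. Proposition.** *For $\psi\in\mathcal A$, the integral*
$$R_\psi(\lambda)=\int_{\mathfrak a^+}e^{-\langle\lambda,y\rangle}\int_{[H]}\mathrm{Eis}(\psi e^{-y})(hg)\,dh\,dy$$
*converges absolutely if $\Re\langle\lambda,\tau\rangle>b$ for all $(\tau,b)\in\mathcal R$. It is a finite sum of quotients of an entire function, bounded in vertical strips, by a product of functions $\tau-b$ with $(\tau,b)\in\mathcal R$.*

*Proof.* The inner integral is the sum of the functions $u_\eta(y)=\int\check\psi(y'-y)\,d\mathsf m_\eta(y')$. Cut $\mathfrak a^+$ by the preimages of the coordinate hyperplanes of $\mathfrak a/\mathfrak s_\eta$, and triangulate without adding rays. Each cone obtained is a direct sum $C'+C''$, where $C'$ is generated by rays of $\mathfrak s_\eta\cap\mathfrak a^+$ and $C''\cap\mathfrak s_\eta=0$.

By (2), integration over $C'$ gives the denominator. By (3), $\max_i\chi_i(y)\gg|y|$ on $C''$. So by (1), $u_\eta$ decays faster than any exponential on $C''$, and integration over $C''$ gives the numerator. The same estimates hold with $|\check\psi|$ in place of $\check\psi$. ∎

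## 3. Normalized spherical functions

### 3.1. Continuation in tubes

By Bochner's theorem [Hö90, Theorem 2.5.10], a holomorphic function on the tube over a connected open set extends to the tube over the convex hull. The extension takes no new values. Applying this after multiplication by $e^{\epsilon(\lambda,\lambda)}$ shows that tame functions have tame extensions.

**3.1.1. Lemma.** *Let a finite group act on a real affine space. Let $\mathcal C'$ be a convex open set whose translates have the whole space as convex hull, and let $\Omega\ne0$ be tame over $\mathcal C'$. Suppose that, for each $u$ in a set of generators, $\Omega$ has a tame extension over the convex hull of $\mathcal C'\cup u\mathcal C'$, and that $\Omega\circ u$ is a positive multiple of $\Omega$ over $\mathcal C'$. Then $\Omega$ extends to a tame, invariant, entire function.*

*Proof.* By Bochner's theorem, there is a largest convex open set $\mathcal D\supset\mathcal C'$ over which $\Omega$ extends tamely. The functional equation extends $\Omega$ over $u^{-1}\mathcal D$, which contains $\mathcal C'$. So $\mathcal D$ is invariant, hence it is the whole space. The multipliers form a positive character of a finite group, so they equal $1$. ∎

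For example, $E_0(\lambda,g)$ is tame. To see this for a simple root $\alpha$, sum first over $B(F)\backslash P_\alpha(F)$, and apply the Phragmén–Lindelöf principle to the resulting normalized Eisenstein series of rank one.

### 3.2. Regularity

Let $\mathcal L$ be obtained from $\mathcal L_v$ by replacing $\zeta_v$ with $\xi$. By (D3), $J$ converges over a translate $\mathcal C'\subset\mathfrak b$ of $\mathcal C$, which we push further inside whenever necessary. Put
$$\Omega_\lambda(g)=J(\lambda,g)/\mathcal L(\lambda).$$

**3.2.1. Theorem.** *The function $\lambda\mapsto\Omega_\lambda(g)$ is entire, tame and $W_X$-invariant.*

*Proof.* Let $J_\eta(\lambda)$ be the integral of $f_\lambda(\eta hg)$ over $H_\eta(\mathbb A)\backslash H(\mathbb A)$, whenever it is defined. These are the intertwining periods of [JLR99]. We ignore positive constant factors. A *zeta product* will mean a finite product of factors $\xi(\ell)^{\pm1}$, where each $\ell$ is an affine function on $\mathfrak b$ whose linear part is positive on $\mathcal C$.

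*Rank one.* Let $\alpha$ be simple, with reflection $s_\alpha$. Let $Y_\eta$ be of maximal rank and open in $Y_\eta P_\alpha$. Integrate first over $H_\eta\backslash(H\cap\eta^{-1}P_\alpha\eta)$. By Lemma 2.1.1, this open subset of $\mathbb P^1$ is $\mathbb P^1$, $\mathbb A^1$ or $\mathbb G_m$. These are the types $G$, $U$ and $T$.

In type $U$, the inner integral is the standard intertwining integral. If $Y_{\eta'}$ is the lower orbit, then
$$J_\eta(\lambda)=\frac{\xi(\alpha)}{\xi(1+\alpha)}J_{\eta'}(s_\alpha\lambda).\tag{3.1}$$
By Tonelli's theorem, the right side converges wherever the left side does.

In type $T$, write $\xi(1+\alpha)f_\lambda$ as a Godement section on the Levi subgroup (see §5.2). Then $\xi(1+\alpha)$ times the inner integral is a Tate integral over $\mathbb A^\times\times\mathbb A^\times$, with exponents
$$\ell=\tfrac{1+\alpha}2+\varsigma,\qquad\ell'=\tfrac{1+\alpha}2-\varsigma,$$
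where $\varsigma$ is an $s_\alpha$-invariant affine function. By Tate's theory, its quotient by $\xi(\ell)\xi(\ell')$ is entire, tame and $s_\alpha$-invariant.

In the domain of convergence, this quotient is bounded by $e^{C(1+|\Im\lambda|)}$ times the inner integral at $\Re\lambda$, with $C$ independent of $h$. Apply the Phragmén–Lindelöf principle in the variable $\alpha$, and then integrate over $h$. We find that
$$J_\eta\cdot\frac{\xi(1+\alpha)}{\xi(\ell)\xi(\ell')}\tag{3.2}$$
is tame and $s_\alpha$-invariant over the union of the segments joining points of convergence to their reflections.

*Generators.* By [Kn95], $W$ acts transitively on the orbits of maximal rank. A simple reflection moves an orbit only in type $U$. The stabilizer of the open orbit acts on $\mathfrak a_X^*$ as $W_X$.

Every orbit $Y$ of maximal rank is reached from the open one by a descending path of type $U$. Choose one such path, with Weyl element $w_Y$. The stabilizer is then generated by the elements $w^{-1}w'$ with $w=w_{s_\alpha Y}$ and $w'=s_\alpha w_Y$, where $Y$ is open in $YP_\alpha$. Those of type $G$ act trivially on $\mathfrak a_X^*$.

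For each of the others, $w\mathfrak b=w'\mathfrak b$. Formulas (3.1) and (3.2) give zeta products $\mathcal L_1,\mathcal L_2$ and a function $J'$ such that
$$J=\mathcal L_1\cdot(J'\circ w)=\mathcal L_2\cdot(J'\circ w')\quad\text{over }\mathcal C'.\tag{3.3}$$
Moreover, $J'$ is tame over the convex hull of $w\mathcal C'\cup w'\mathcal C'$. In type $U$, it is the integral for the lower orbit, which converges on the hull by Hölder's inequality. In type $T$, it is (3.2).

*Comparison at good places.* The same argument gives (3.3) for $J_v(\cdot,1)$ at almost all $v$. The function $J'_v$ has a single Laurent expansion over the hull. So the expansions of
$$(\mathcal L_v/\mathcal L_{1,v})\circ w^{-1}\qquad\text{and}\qquad(\mathcal L_v/\mathcal L_{2,v})\circ w'^{-1},$$
both with constant term one, coincide. Hence so do their logarithms, which have the form $\sum_\ell n_\ell\sum_kq_v^{-k\ell}/k$. As this holds for infinitely many $q_v$, the two products involve the same functions $\ell$ with the same multiplicities.

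Therefore $\mathcal L'=(\mathcal L/\mathcal L_1)\circ w^{-1}$ equals $(\mathcal L/\mathcal L_2)\circ w'^{-1}$. Its arguments $\ell$ are large on both $w\mathcal C'$ and $w'\mathcal C'$. So $J'/\mathcal L'$ is tame over the hull, and it extends both $\Omega\circ w^{-1}$ and $\Omega\circ w'^{-1}$. Now apply Lemma 3.1.1. ∎

*Remark.* The proof also applies to $\Omega_v=J_v/\mathcal L_v$ at any single place. The only change is that the choices of base points and the $\epsilon$-factors contribute factors $e^y$, with $y\in\mathfrak a$, to the functional equations. A cocycle of $W_X$ in a real vector space is a coboundary. So $\Omega_v$ is entire, and $e^{y_0}\Omega_v$ is $W_X$-invariant for some $y_0\in\mathfrak a$.

## 4. The first formula

### 4.1. The rational model

Put
$$\Xi_G=\prod_{\alpha>0}\Xi(1+\alpha),\qquad\omega=\prod_{\alpha>0}\frac{\alpha}{\alpha-1},\qquad\sigma_G=\prod_{\alpha\in\check\Phi}\frac\alpha{\alpha-1},$$
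so that $\Xi_GE=\omega E_0$. For a tame entire function $a$, and for $\psi\in\mathcal A^W$, put
$$a^\natural=\frac1{|W|}\sum_{w\in W}\Big(a\prod_{\alpha>0}\frac{\alpha+1}\alpha\Big)\circ w,\qquad\Upsilon(\cdot,y)=|W|\,(e^{-y})^\natural,\qquad\widetilde\psi(y)=\int_{\gg0}\psi\, e^{-y}\omega .$$
The function $a^\natural$ is entire and tame, and $1^\natural=1$. Shifting the contour shows that $\widetilde\psi$ decays faster than any exponential on $\mathfrak a^+$. Write $\psi^-(\lambda)=\psi(-\lambda)$. The next lemma is a form of the inversion formula for Yang's system [HO97].

**4.1.1. Lemma.** *For $\psi,\psi_1\in\mathcal A^W$,*
$$\int_{\gg0}\psi\, a\,\omega=\int_{\gg0}\psi\, a^\natural\omega,\tag{4.1}$$
$$\psi(-\lambda)=\int_{\mathfrak a^+}\widetilde\psi(y)\,\Upsilon(\lambda,y)\,dy,\tag{4.2}$$
$$\int_{\gg0}\psi\,\psi_1\,\omega=|W|\int_{\mathfrak a^+}\widetilde\psi(y)\,\widetilde{\psi_1^-}(y)\,dy.\tag{4.3}$$

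*Proof.* In (4.1), replace $\alpha\pm1$ by $\alpha\pm\hbar$. Both sides become entire in $\hbar$. For $\hbar<0$ we can move to $\Re\lambda=0$ and average over $W$. Then both sides equal $\int\psi\, a^\natural\sigma_G$.

For (4.2), sum the translates of $\psi$ by $2\pi i\epsilon^{-1}\Lambda^*$. This gives an invariant holomorphic function on the torus with characters $e^y$, $y\in\epsilon\Lambda$. Expand it in Hall–Littlewood polynomials $P_y$ with parameter $t=e^\epsilon$. By Kato's formula [Ka82], the coefficient of $P_y$ is
$$\epsilon^{\dim\mathfrak a}\int_{\gg0}\psi\,e^{-y}\prod_{\alpha>0}\frac{1-e^{-\epsilon\alpha}}{1-te^{-\epsilon\alpha}}.$$
The integral is $O(e^{-N|y|})$ for every $N$, uniformly in $\epsilon$, and it tends to $\widetilde\psi(y)$ as $\epsilon\to0$. For regular $y$ we have
$$P_y=\sum_w\Big(e^y\prod_{\alpha>0}\frac{1-te^{-\epsilon\alpha}}{1-e^{-\epsilon\alpha}}\Big)\circ w,$$
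and for singular $y$ this sum is divided by a number $\ge1$. At a regular point $-\lambda$, the expansion is therefore a Riemann sum converging to (4.2). The general case follows by continuity.

For (4.3), substitute $\lambda\mapsto-w_0\lambda$, where $w_0$ is the longest element. This preserves $\omega$. Then insert (4.2), and apply (4.1) with $a=e^{-y}$. ∎

### 4.2. Regularization

Fix $\mathsf e$, and put
$$\psi_0=e^{(\lambda,\lambda)-(c,c)},\qquad\mathcal K_y=\mathrm{Eis}(\Xi_G\psi_0e^{-y})=\widetilde{\psi_0E_0}(y),\qquad R=R_{\Xi_G\psi_0}.$$
Apply (4.3) to $\psi_0E_0$ and integrate over $[H]$. We obtain our first formula.

**4.2.1. Proposition.** *For $\psi\in\mathcal A^W$ we have $\ \mathcal P(\Xi_G\psi_0\psi)=|W|\int_{\gg0}\psi^-R\,\omega$.*

Since $-c\in Wc$, formula (4.2) shows that the entire family
$$\phi^{(s)}=n_{\mathsf e}^{-1}\int_{\mathfrak a^+}\mathcal K_y\,\Upsilon(c,y)\,e^{-s\langle\rho,y\rangle}dy$$
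equals $\phi_{\mathsf e}$ at $s=0$. There is a unique finite combination $\mathsf D$ of derivatives at points of $Wc$ such that $\Upsilon(c,y)=\mathsf D(e^{-y})$. By Proposition 2.2.2, for $\Re s\gg0$,
$$\int_{[H]}\phi^{(s)}(hg)\,dh=n_{\mathsf e}^{-1}\,\mathsf D\big(R(\cdot+s\rho)\big).$$

We shall see in Proposition 7.2.1 that $\mathsf D$ is supported on $\mathcal E_{\mathsf e}$. So if $\mathsf e$ is non-critical, the right side is holomorphic at $s=0$. Its value there is the *regularized period*:
$$\int_{[H]}\phi_{\mathsf e}(hg)\,dh=n_{\mathsf e}^{-1}\,\mathsf D(R).\tag{4.4}$$
If $\mathsf e$ is convergent, Proposition 2.2.2 and Fubini's theorem show that the integral converges absolutely and satisfies (4.4).

## 5. The second formula

### 5.1. The statement

The point $[1,0]\in\check M$ is fixed by $\deg-\,\lambda$ for every $\lambda\in\mathfrak b$. Its tangent weights are affine functions on $\mathfrak b$. Up to constant functions, they form the multiset
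$$\mathcal T=\{\alpha\}_{\check\Phi}-\{\gamma\}_{\check\Phi_X}+\{r_\theta-\theta\}_\Theta.$$
We remove the constant members from $\mathcal T$. Let $\mathcal T^+$ consist of the members whose linear part is positive on $\mathcal C$. By (D1), $\mathcal T=\mathcal T^+\sqcup(1-\mathcal T^+)$. Put
$$\Xi_X=\prod_{\ell\in\mathcal T^+}\Xi(\ell),\qquad\sigma_X=\frac{\prod_{\gamma\in\check\Phi_X}\gamma}{\prod_{\theta\in\Theta}(\theta-r_\theta)}.$$
Both are $W_X$-invariant, the first because $\Xi(s)=\Xi(1-s)$. We have
$$\mathcal L\cdot{\prod_{\alpha>0}}'\xi(1+\alpha)=\prod_{\mathcal T^+}\xi(\ell)=\pm\frac{\Xi_X}{\prod_{\mathcal T}\ell}=\pm\,\Xi_X\,\sigma_X\,{\prod_{\alpha>0}}'\alpha^{-2}.\tag{5.1}$$
For a finite place $v$ with residue field of order $q$, put
$$t_v=\prod_{\alpha>0}\frac{q^{\alpha/2}-q^{-\alpha/2}}\alpha.$$
This function is entire, even, $W$-invariant, and positive on $\mathfrak a^*$.

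**5.1.1. Theorem.** *For almost every $v$ there is a constant $C_v\ne0$ such that, for all $g$ with $g_v\in K_v$ and all $\psi\in\mathcal A^W$,*
$$\mathcal P(\Xi_Gt_v\psi)=C_v\int\psi\,t_v\,\Omega(g)\,\Xi_X\,\sigma_X\,\beta_v^{-1}\,d\lambda.\tag{5.2}$$
*The integral is over $\lambda\in\mathfrak b_{\mathbb C}$ with fixed real part in $\mathcal C'$. The integrand times $\prod_{\Theta^+}(\theta-r_\theta)$ is of class $\mathcal A$ on $\mathfrak b_{\mathbb C}$.*

For these pseudo-Eisenstein series, this is a form of [Sa13, Theorem 10.0.2] with no remainder.

### 5.2. A section of small support

Let $I\subset K_v$ be the standard Iwahori subgroup. Let $f^I_\lambda$ be $f_\lambda$ times the characteristic function of $\{g:g_v\in B_vI\}$, and let $E^I(\lambda)$ be its Eisenstein series. Put
$$a_v=\prod_{\alpha>0}\frac{q^{\alpha/2}(1-q^{-1-\alpha})}{1+\alpha},\qquad\varphi=\int_{\gg0}\psi\,\Xi_G\,a_v\,E^I\,d\lambda .$$
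The function $a_v$ is entire.

**5.2.1. Lemma.** *The function $\varphi$ is $K_v$-invariant.*

*Proof.* The group $K_v$ is generated by the parahoric subgroups $K_\alpha\supset I$ of the simple roots. Fix $\alpha$, and restrict the sum defining $E^I$ to $B(F)\backslash P_\alpha(F)$. It suffices to show that the resulting wave packet is $K_\alpha$-invariant. It is supported where $g_v\in P_{\alpha}(F_v)I$. So it is enough to show that its restriction to the Levi subgroup $M(\mathbb A)$ is $M(\mathfrak o_v)$-invariant.

On $M(\mathbb A)$, the section is a character depending only on $\lambda+s_\alpha\lambda$, times the corresponding section for $\mathrm{PGL}_2$ with parameter $s=\alpha(\lambda)$. For a Schwartz function $\Phi$ on $\mathbb A^2$, consider the Godement section
$$|\det g|^{\frac{1+s}2}\int_{\mathbb A^\times}\Phi((0,a)g)\,|a|^{1+s}d^\times a .$$
Its Eisenstein series satisfies $E(\Phi,s)=E(\widehat\Phi,-s)$, for the symplectic Fourier transform. Its only poles are simple poles at $s=\pm1$, with constant residues.

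Take $\Phi$ standard outside $v$, and let $d$ be the absolute discriminant of $F$. For $\Phi_v=1_{\mathfrak p\times\mathfrak o^\times}$, the section is a constant times
$$d^{-s/2}\,\xi(1+s)\,(1-q^{-1-s})\,f^I.$$
Modulo $M(\mathfrak o_v)$-invariant functions, we may replace $\Phi_v$ by $1_{\mathfrak p\times\mathfrak o}$. The Fourier transform of this function is $q^{-1}1_{\mathfrak p\times\mathfrak o}(\varpi\,\cdot)$. So for this choice, $(dq)^{s/2}E(\Phi,s)$ is even in $s$.

The factor $\psi$ is even in $s$, and so is the product of the factors of $\Xi_Ga_v$ from the other positive roots. The integrand is therefore an even entire function times $s\,(dq)^{s/2}E(\Phi,s)$. It is odd, so its integral in $s$ is half the sum of its residues at $\pm1$. These are $M(\mathfrak o_v)$-invariant. ∎

*Proof of Theorem 5.1.1.* Averaging over $K_v$ gives $\varphi=[K_v:I]^{-1}\mathrm{Eis}(\Xi_Ga_v\psi)$. Macdonald's identity
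$$\sum_w\prod_{\alpha>0}\frac{1-q^{-1-w\alpha}}{1-q^{-w\alpha}}=\sum_wq^{-l(w)}$$
shows that $a_v^\natural$ is a positive multiple of $t_v$. By (4.1), $\varphi$ is a positive multiple of $\mathrm{Eis}(\Xi_Gt_v\psi)$.

Now unfold the period of $\varphi$ as in (2.1), using its definition, with $g_v=1$. For almost all $v$ we have $I=B(\mathfrak o_v)(H_v\cap I)$. So $\eta h_v\in B_vI$ is possible only for the open double coset. For $\eta=1$, the local integral of $f^I_\lambda$ is a positive constant. By Fourier inversion on $\mathfrak s_1$, the period is a constant multiple of the integral over $\mathfrak b_{\mathbb C}$ of
$$\psi\,\Xi_G\,a_v\,\Omega(g)\,\mathcal L/\mathcal L_v .$$
We have $\Xi_Ga_v=t_v\prod_{\alpha>0}\alpha^2\,\xi(1+\alpha)\,\zeta_v(\alpha)/\zeta_v(1+\alpha)$. Together with (5.1), this gives (5.2).

Finally, the numerator of $\beta_v^{-1}$ cancels the poles of $\sigma_X$ coming from $-\Theta^+$. Its denominator $\prod_{\gamma>0}(1-q^{-\gamma})$ divides $t_v\prod_{\gamma>0}\gamma$. This proves the last assertion. ∎

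# Part 2. The formula with fixed points

## 6. Residues and semistability

### 6.1. Jeffrey–Kirwan residues

We recall the residues of [JK95, BV99]. Let $\Sigma$ be a finite family of real affine functions whose linear parts $\bar\ell$ lie in an open half-space. Let $\Sigma_p$ be the subfamily vanishing at a real point $p$. Let $T$ be the image of Lebesgue measure on $\mathbb R_{\ge0}^{\Sigma_p}$ under $(t_\ell)\mapsto\sum t_\ell\bar\ell$. Near a generic point $z$, the measure $T$ has a homogeneous polynomial density $T_z$.

For $\varphi=\varphi_0/\prod_{\Sigma_p}\ell$, with $\varphi_0$ holomorphic at $p$, put
$$\mathrm{JK}_{p,z}(\varphi)=\big(\varphi_0(p+\partial)\,T_z\big)(0).$$
This does not change when $\Sigma$ is enlarged, because differentiating $T$ along $\bar\ell$ removes $\ell$ from the family. It does depend on the signs of the functions $\ell$. These will always be $\alpha-1$, $\tau-b$ or $\theta-r_\theta$, as written. Note that
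$$\mathrm{JK}_{p,z}(\varphi\, e^{tz})=e^{t\langle p,z\rangle}\big(\varphi_0(p+\partial)T_z\big)(tz).\tag{6.1}$$

**6.1.1. Lemma.** *Let $\varphi\prod_\Sigma\ell\in\mathcal A$, and let $z$ be generic. Then for every $N$, as $t\to+\infty$,*
$$\int_{\Re\ell>0}\varphi\,e^{tz}\,d\lambda=\sum_p\mathrm{JK}_{p,z}(\varphi\,e^{tz})+O(e^{-Nt}).$$
*Only the finitely many $p$ at which the linear parts of $\Sigma_p$ span can contribute.*

*Proof.* By partial fractions, we may assume that the denominator is a monomial in functions with independent linear parts. Complete these to a system of coordinates. If $z$ is outside the cone of the linear parts, we can move the contour to infinity without crossing a pole. Otherwise the linear parts form a basis, since $z$ is generic. Moving each coordinate to the left then leaves the iterated residue, which is $\mathrm{JK}$. ∎

### 6.2. The non-abelian case

Let $\mathsf L$ be a connected complex reductive group, with Borel subgroup $\mathsf B$, roots $\Psi$ and Weyl group $W_{\mathsf L}$. Let $\chi$ be a rational multiple of a character of $\mathsf L$. A *$\chi$-semi-invariant* on an $\mathsf L$-module is a polynomial $p$ with $p(lv)=\chi(l)^Np(v)$ for some $N>0$. A point is *semistable* if some such $p$ does not vanish at it.

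The next lemma is a form of the abelianization principle of [GP90, JK95]. We include a proof, because $\chi$ need not be a regular value of the moment map.

**6.2.1. Lemma.** *Let $\mathsf V$ be a $\mathsf B$-submodule of an $\mathsf L$-module $\mathsf V'$, with weights in an open half-space. Let $T$ be the measure attached to these weights.*

1. *If $\mathsf V$ contains no semistable point of $\mathsf V'$, then for every polynomial $\varphi$ we have $\sum_{w\in W_{\mathsf L}}\operatorname{sgn}(w)\,(\varphi(\partial)T)\circ w=0$ near $\chi$. In particular, if $\mathsf V=\mathsf V'$ then $\prod_{\gamma\in\Psi}\partial_\gamma\,T=0$ near $\chi$.*
2. *Let $\mathsf V=\mathsf V'$. Suppose that the non-vanishing locus of a $\chi$-semi-invariant $p$ is a single orbit $\mathsf L/\Gamma$, with $\Gamma$ finite. Then $\prod_{\gamma\in\Psi}\partial_\gamma\,T=|W_{\mathsf L}|/|\Gamma|$ near $\chi$.*

*Proof.* For weights $y_1,\dots,y_k$, let $\mathsf p(x)$ be the coefficient of $e^x$ in $\prod_i(1-e^{y_i})/\prod(1-e^\theta)$, where $\theta$ runs over the weights of $\mathsf V$. As $\epsilon\to0$ we have, in the sense of distributions,
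$$\epsilon^{\dim\mathsf V-k}\sum_x\mathsf p(x)\,\delta_{\epsilon x}\longrightarrow\partial_{y_1}\cdots\partial_{y_k}T.\tag{6.2}$$
Let $U_x$ be the irreducible module of highest weight $x$.

(1) By the Borel–Weil–Bott theorem,
$$n(x)=\sum_w\operatorname{sgn}(w)\,\mathsf p\big(w(x+\rho_{\mathsf L})-\rho_{\mathsf L}\big)$$
is the multiplicity of $U_x^*$ in the Euler characteristic of a virtual equivariant bundle on $\mathsf L\times^{\mathsf B}\mathsf V$. This variety is projective over the closed subvariety $\mathsf{LV}\subset\mathsf V'$. So the cohomology groups are finitely generated modules over $\mathbb C[\mathsf{LV}]$.

Hence the dominant $x$ with $n(x)\ne0$ stay at bounded distance from a rational polyhedral cone, namely the one spanned by the $x$ for which $U_x^*$ occurs in $\mathbb C[\mathsf{LV}]$. By assumption, $\chi$ is not in this cone. So $n$ vanishes far out in a $W_{\mathsf L}$-stable conical neighborhood of $\chi$, and (6.2) gives the claim. For the last assertion, take $\varphi=\prod_{\gamma>0}\gamma$.

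(2) Take the $y_i$ to be the negative roots. Then $\mathsf p(x)$, for dominant $x$, is the multiplicity of $U_x^*$ in $\mathbb C[\mathsf V]$.

Matrix coefficients of $U_{x'}$ are polynomials of degree $O(|x'|)$ in finitely many fixed functions on $\mathsf L$. So those which descend to $\mathsf L/\Gamma$ have poles of order $O(|x'|)$ along $p=0$. Multiplying by powers of $p$, we get $\mathsf p(x)=\dim U_x^\Gamma$ for all large dominant $x$ in a conical neighborhood of $\chi$.

Write $\dim U_x^\Gamma$ as the average of the character over $\Gamma$. Non-central elements contribute terms of lower order than the Weyl dimension polynomial. Non-trivial central elements contribute oscillating terms. By (6.2), and by anti-invariance under $W_{\mathsf L}$, we get
$$\prod_{\gamma<0}\partial_\gamma\,T=\frac1{|\Gamma|}\prod_{\gamma>0}\frac{\langle x,\gamma^\vee\rangle}{\langle\rho_{\mathsf L},\gamma^\vee\rangle}$$
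near $\chi$. The operator $\prod_{\gamma>0}\partial_\gamma$ takes the last product to $|W_{\mathsf L}|$. ∎

### 6.3. Kempf's lemma

For rational $\lambda\in\mathfrak a^*$, let $\check G_\lambda$ be its centralizer, $\check{\mathfrak g}_\lambda(i)$ its $i$-eigenspace, and $P(\lambda)$ the parabolic subgroup with non-negative eigenvalues. For $\check G_\lambda$ and its subgroups, semistability will refer to $\chi=\lambda^\flat$. The following is a consequence of Kempf's theory of optimal cocharacters [Ke78]; we give a direct proof.

**6.3.1. Lemma.** *Let $\mathsf V''$ be a $\check G$-module with an invariant rational grading. Let $m$ be a semistable point of the $\check G_\lambda$-module $\ker(\lambda-\deg)$. Then the stabilizer of $m$ in $\check G$ lies in $P(\lambda)$.*

*Proof.* Let $gm=m$. Write $\mathsf V''_{\lambda\ge\deg}$ for the sum of the eigenspaces of $\lambda-\deg$ with non-negative eigenvalue. It is stable under $P(\lambda)$. The point $m$ lies in this subspace for both $\lambda$ and $g\lambda$.

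The groups $P(\lambda)$ and $P(g\lambda)$ share a maximal torus. So there are $u$ and $u'$ in their respective unipotent radicals such that $\lambda'=uu'g\lambda$ commutes with $\lambda$. The point $um$ lies in $\mathsf V''_{\lambda'\ge\deg}$. Hence so does its component in $\ker(\lambda-\deg)$, which is $m$.

Thus $\lambda'-\lambda$ is non-negative on the weights of $m$. By semistability, $\lambda^\flat$ is a non-negative combination of these weights, so $(\lambda,\lambda'-\lambda)\ge0$. Since $\lambda$ and $\lambda'$ have the same length, $\lambda'=\lambda$. Therefore $P(g\lambda)=P(\lambda)$, and $g\in P(\lambda)$. ∎

## 7. The formula

### 7.1. Residues of the two densities

Let $\lambda\in Wc$. The conjugates of $\mathsf e$ in $\check{\mathfrak g}_\lambda(1)$ form the open $\check G_\lambda$-orbit, whose stabilizer is conjugate to $Z_{\mathsf e}$. This orbit is the non-vanishing locus of
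$$p_G(x)=\prod_{i>0}\det\big((\operatorname{ad}x)^{2i}:\check{\mathfrak g}_\lambda(-i)\to\check{\mathfrak g}_\lambda(i)\big)^i,$$
a semi-invariant of weight $\sum_\alpha\alpha(\lambda)\alpha=\lambda^\flat$.

Let $\sigma_G'(\lambda)$ and $\sigma'_X(\lambda)$ be the values of $\sigma_G$ and $\sigma_X$ with all vanishing factors removed. Let $z$ be generic and near $c^\flat$, and let $\varphi$ be holomorphic at $c$. Lemma 6.2.1(2) gives
$$\mathrm{JK}_{c,z}(\sigma_G\varphi)=k_{\mathsf e}\,\varphi(c),\qquad k_{\mathsf e}:=\frac{|W_c|}{|Z_{\mathsf e}|}\,\sigma'_G(c).\tag{7.1}$$

We turn to $\check M$. If $[g,v]$ is fixed by $\deg-\,c$, then $\operatorname{Ad}(g^{-1})c-\rho_{(X)}$ is a semisimple element of $\check{\mathfrak g}_X$. So the components of the fixed locus are indexed by $\lambda\in(Wc\cap\mathfrak b)/W_X$. After conjugating $c$ to $\lambda$, the component is
$$\check M_\lambda=\check G_\lambda\times^{\check G_{X,\lambda}}V_\lambda .$$
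Here $\check G_{X,\lambda}=\check G_X\cap\check G_\lambda$, and $V_\lambda$ is the sum of the weight spaces with $\theta(\lambda)=r_\theta$. The moment map sends $\check M_\lambda$ to $\check{\mathfrak g}_\lambda(1)$.

For $m\in\mathcal F_{\mathsf e}$, we define $\lambda(m)$ to be the index of the component containing $m$. Let $\mathcal F_{\mathsf e,\lambda}$ be the set of fixed points with index $\lambda$.

**7.1.1. Proposition.** *Assume that $\mathcal F_{\mathsf e}$ is finite. Let $\lambda\in Wc\cap\mathfrak b$, let $\varphi$ be holomorphic at $\lambda$, and let $z$ be generic and near $\lambda^\flat$. Then, on $\mathfrak b$,*
$$\mathrm{JK}_{\lambda,z}(\sigma_X\varphi)=\frac{|W_{X,\lambda}|\,|\mathcal F_{\mathsf e,\lambda}|}{|Z_{\mathsf e}|}\,\sigma_X'(\lambda)\,\varphi(\lambda).$$

*Proof.* We apply Lemma 6.2.1 to $\mathsf L=\check G_{X,\lambda}$ and $\mathsf V=\mathsf V'=V_\lambda$. The weights lie in an open half-space because $r_\theta>0$.

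Suppose that $\mathcal F_{\mathsf e,\lambda}\ne\emptyset$. The locus $p_G\circ\mu\ne0$ in $\check M_\lambda$ is $\check G_\lambda\times^{Z_{\mathsf e}}\mathcal F_{\mathsf e,\lambda}$. It is irreducible, so it is a single orbit, whose stabilizer $\Gamma$ has order $|Z_{\mathsf e}|/|\mathcal F_{\mathsf e,\lambda}|$. Its intersection with $V_\lambda$ is $\check G_{X,\lambda}/\Gamma$. So part (2) of the lemma applies.

Suppose that $\mathcal F_{\mathsf e,\lambda}=\emptyset$. By part (1), it suffices to show that $V_\lambda$ has no semistable point. Assume that $m$ is one. A semi-invariant on $V_\lambda$ extends to a $\check G_\lambda$-semi-invariant on $\check M_\lambda$, and then by zero to the whole fixed locus. Embed $\check M$ equivariantly as a closed subvariety of a graded $\check G$-module, and lift the semi-invariant to $\ker(\lambda-\deg)$. By Lemma 6.3.1, the stabilizer $\check{\mathfrak g}_m$ meets $\check{\mathfrak g}_\lambda(-1)$ trivially.

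The image of $d\mu$ at $m$ is $\check{\mathfrak g}_m^\perp$. Taking fixed parts, we see that $\mu:\check M_\lambda\to\check{\mathfrak g}_\lambda(1)$ is submersive at $m$. So its image meets the open orbit. This contradicts $\mathcal F_{\mathsf e,\lambda}=\emptyset$. ∎

### 7.2. Exponents

The function $R$ may have poles at points of $Wc$ outside $\mathcal E_{\mathsf e}$, even when the period converges. We show that they do not matter.

**7.2.1. Proposition.** *The distribution $\mathsf D$ is supported on $\mathcal E_{\mathsf e}$. Let $R_1$ be an entire function divided by a product of functions $\tau-b$, with $\tau\in\Lambda$ dominant and non-zero, none of which vanishes on $\mathcal E_{\mathsf e}$. Let $\varphi$ be entire and $W$-invariant, and let $z$ be generic and near $c^\flat$. Then*
$$\sum_{w\in W}\mathrm{JK}_{wc,wz}(\varphi\,R_1\,\omega\,e^{twz})=k_{\mathsf e}\,\varphi(c)\,e^{t\langle c,z\rangle}\,\mathsf D(R_1).\tag{7.2}$$

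The first assertion is the analog of a result of Reeder; see [Bo26b, §1.3.1].

*Proof.* Let $\lambda\in Wc\smallsetminus\mathcal E_{\mathsf e}$. We first show that the terms with $wc=\lambda$ cancel.

Let $\tau_i-b_i$ be the denominators of $R_1$ which vanish at $\lambda$. Let $v_i$ be a highest weight vector of the irreducible $\check G$-module $U_{\tau_i}$. Put
$$\mathsf V''=\check{\mathfrak g}\oplus\bigoplus_iU_{\tau_i},\qquad\mathsf V=\check{\mathfrak n}_\lambda(1)\oplus\bigoplus_i\mathbb Cv_i,$$
where $\check{\mathfrak n}_\lambda(i)=\check{\mathfrak n}\cap\check{\mathfrak g}_\lambda(i)$. Give $\check{\mathfrak g}$ degree $1$ and $U_{\tau_i}$ degree $b_i$. Then $\mathsf V$ lies in $\mathsf V'=\ker(\lambda-\deg)$, and it is stable under the standard Borel subgroup of $\check G_\lambda$. Its weights are the linear parts of the denominators of $R_1\omega$ at $\lambda$.

Suppose that $(x,v)\in\mathsf V$ is semistable. The algebra $\check{\mathfrak n}$ kills $v$. So by Lemma 6.3.1, no non-zero element of $\check{\mathfrak n}_\lambda(-1)$ commutes with $x$. Passing to orthogonal complements gives
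$$\check{\mathfrak n}_\lambda(1)+[\check{\mathfrak g}_\lambda(0),x]=\check{\mathfrak g}_\lambda(1).$$
Hence $\check G_\lambda\cdot\check{\mathfrak n}_\lambda(1)$ is dense in $\check{\mathfrak g}_\lambda(1)$. This contradicts $\lambda\notin\mathcal E_{\mathsf e}$.

So Lemma 6.2.1(1) applies to $\mathsf V$. The directions $wz$ with $wc=\lambda$ form the $W_\lambda$-orbit of a point $z'$ near $\lambda^\flat$. The numerator of $\varphi R_1\omega$ at $\lambda$ is $\pi\varphi_1$, where $\pi$ is the product of the positive roots of $\check G_\lambda$ and $\varphi_1$ is holomorphic. By (6.1), the sum of our terms is $e^{t\langle c,z\rangle}$ times the value at $tz'$ of
$$\pi(\partial)\sum_{w\in W_\lambda}\operatorname{sgn}(w)\,\big(\varphi_1(\lambda+\partial)T\big)\circ w.$$
This vanishes by the lemma.

It follows that the left side of (7.2) depends only on jets of $R_1$, of bounded order, at the points of $\mathcal E_{\mathsf e}$. For $R_1=e^{-y}$, it equals $\mathrm{JK}_{c,z}(\varphi\,\sigma_G\,\Upsilon(\cdot,y)\,e^{tz})$, and (7.2) follows from (7.1). The functions $e^{-y}$ span all jets of bounded order on a finite set, and $k_{\mathsf e}\ne0$. Both assertions follow. ∎

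### 7.3. Proof of Theorem 1.2.1

Fix $g$. Choose $v$ as in Theorem 5.1.1 and (D3), with $g_v\in K_v$. Let $z$ be generic and near $c^\flat$. We compute in two ways the asymptotics, as $t\to+\infty$, of
$$Q(t)=\mathcal P\Big(\Xi_G\,t_v\,\psi_0^2\sum_{w\in W}e^{-twz}\Big).$$
By Lemma 6.1.1, each of our two formulas expresses $Q(t)$ as an exponential polynomial, up to an error which is $O(e^{-Nt})$ for every $N$. The two exponential polynomials must be equal. We compare their coefficients of $e^{t\langle c,z\rangle}$. Since $z$ is generic, a residue at $p$ in the direction $wz$ contributes only if $p=wc$.

By Propositions 4.2.1, 2.2.2 and 7.2.1, this coefficient is
$$|W|\,k_{\mathsf e}\,t_v(c)\,\mathsf D(R).\tag{7.3}$$

For the second formula, put $z'=-w_0z$. This point is also near $c^\flat$. We have $\sum_w e^{-twz}=\sum_w e^{twz'}$ and $\langle c,z'\rangle=\langle c,z\rangle$. So in (5.2) we must add the residues at $wc$ in the direction $wz'$, over all $w$ with $wc\in\mathfrak b$.

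Group these $w$ into cosets $W_Xw$, and transport the residues of each coset to one point. Apart from the exponential and $\beta_v^{-1}$, the integrand is $W_X$-invariant. So this replaces $\beta_v^{-1}$ by $\sum_u\beta_v^{-1}\circ u$, which is a non-zero constant by (D3). There are $|W_c|/|W_{X,\lambda}|$ cosets above each orbit $W_X\lambda$. By Proposition 7.1.1, the coefficient is
$$C_v'\,t_v(c)\,\frac{|W_c|}{|Z_{\mathsf e}|}\sum_{m\in\mathcal F_{\mathsf e}}\sigma_X'(\lambda(m))\,\Xi_X(\lambda(m))\,\Omega_{\lambda(m)}(g),\tag{7.4}$$
where $C_v'\ne0$ is independent of $\mathsf e$ and $g$. Comparing (7.3) and (7.4) gives
$$\mathsf D(R)=\frac{C_v'}{|W|}\sum_{m\in\mathcal F_{\mathsf e}}\frac{\sigma_X'(\lambda(m))\,\Xi_X(\lambda(m))}{\sigma'_G(c)}\,\Omega_{\lambda(m)}(g).\tag{7.5}$$

It remains to identify the coefficients. Fix $m$, and put $\lambda=\lambda(m)$. The Slodowy slice is transversal to the adjoint orbits. So the multiset of weights of $T_m\check M$ is $\mathcal N\sqcup\mathcal O$, where $\mathcal N$ is that of $T_m\check M_{\mathsf e}$ and
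$$\mathcal O=\bigsqcup_j\{1-j,\dots,j\}$$
is that of $\check{\mathfrak g}/\check{\mathfrak g}^{\mathsf f}$. Weights are constant along $\check M_\lambda$. So $\mathcal N\sqcup\mathcal O$ is also the multiset of values of $\mathcal T$ at $\lambda$, together with a fixed multiset of integers, by (D2).

Write $\Pi$ for the product of the non-zero members of a multiset. Write $\approx$ for equality up to a non-zero factor independent of $\mathsf e$ and $m$. Then
$$\Xi_X(\lambda)\approx\prod_{\{\ell,1-\ell\}\subset\mathcal N}\Xi(\ell)\cdot\prod_j\Xi(1)\cdots\Xi(j),$$
$$\sigma'_X(\lambda)\approx\frac{\Pi(\{\alpha(c)\})}{\Pi(\mathcal N)\,\Pi(\mathcal O)},\qquad\sigma_G'(c)\approx\frac{\Pi(\{\alpha(c)\})}{\Pi(\mathcal O)\prod_j(j+1)}.$$
The signs in the last two relations are constant. Indeed, the numbers of vanishing denominators are $\dim V_\lambda=\dim\check G_{X,\lambda}$ and $\dim\check{\mathfrak g}_c(1)=\dim\check G_c$, and these have the parities of the ranks.

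Finally, $\Xi(\ell)/(\ell(1-\ell))=-\xi(\ell)$, and $\mathcal N$ consists of $\frac12\dim\check M-\sum j$ pairs. So the coefficient of $\Omega_{\lambda(m)}$ in (7.5) is $\approx n_{\mathsf e}L(m)$.

By (4.4), this proves (1.1) for all $\mathsf e$ and all $g$ with $g_v\in K_v$, with a constant depending at most on $v$. If the sum in (1.1) is non-zero for some $\mathsf e$ and $g$, then this constant is the same for almost all $v$. If it is always zero, any constant will do. ∎

# Part 3. Applications

## 8. Orthogonal groups

Let $X=\mathrm{SO}_n\backslash(\mathrm{SO}_n\times\mathrm{SO}_{n+1})$ as in Theorem 1.3.1. Here $H_1$ is trivial and $\check G_X=\check G=\mathrm{Sp}(V_1)\times\mathrm{SO}(V_2)$. The variety $\check M=V_1\otimes V_2$, placed in degree $\frac12$, is a dual of $X$. The set $\Theta^+$ consists of the weights which are positive on $\rho$, and the constant in (D3) is $\beta_v(\rho)^{-1}$. See [Sa13, Theorem 7.2.1, Example 7.2.5] and [KMS03].

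### 8.1. Convergence and fixed points

A distinguished $\mathsf e$ has Jordan blocks of distinct even sizes on $V_1$, and of distinct odd sizes on $V_2$. The pair of parameters is *relevant* [GGP20] if the blocks can be matched in pairs whose sizes differ by one. A block of size one may remain unmatched.

**8.1.1. Lemma.** *Every distinguished $\mathsf e$ is convergent. The set $\mathcal F_{\mathsf e}$ has $2^k$ elements if the pair is relevant, where $k$ is the number of blocks of $V_1$. Otherwise it is empty.*

*Proof.* The rays of the fan are generated by vectors with entries $0,\pm1$. If $d$ entries are non-zero, then $b=d/2$. For $c'\in\mathcal E_{\mathsf e}$, the number $\langle c',\tau\rangle$ is the sum of the traces of $c$ on two isotropic subspaces of dimension $d$, one in each $V_i$, both stable under $c$ and $\mathsf e$.

Each of these subspaces is a direct sum of graded $\mathsf e$-strings. The mean weight of a string is a non-negative element of $\frac12\mathbb Z$. It is zero only if the string is an $\mathfrak{sl}_2$-submodule. Since $V_i$ is multiplicity-free, no non-zero submodule is isotropic. So each mean weight is at least $\frac12$, and $\langle c',\tau\rangle\ge d>b$.

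View a point of $\check M$ as an odd orthosymplectic operator $\mathsf x$ on $V_1\oplus V_2$. The moment map is $\mathsf x\mapsto\mathsf x^2$, up to scalars which can be absorbed by conjugation. A point of $\mathcal F_{\mathsf e}$ has $\mathsf h$-weight one and satisfies $\mathsf x^2=\mathsf e$, so it commutes with $\mathsf e$. It is therefore given by one scalar $t_a$ for each pair of blocks of sizes $a$ and $a+1$.

The component of $\mathsf x^2$ from the block of size $a$ to the block of size $a+2$ is a non-zero multiple of $t_at_{a+1}$, and it must vanish. So the non-zero $t_a$ define a matching, which must cover every block of size greater than one. Starting from the largest block, we see that there is at most one such matching. On a matched pair, the equation $\mathsf x^2=\mathsf e$ has exactly two solutions. They are given, up to sign, by the odd raising operator of the irreducible representation of $\mathfrak{osp}(1|2)$. ∎

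For a fixed point $m$, the weights of $T_m\check M$ are the integers $\frac12-\theta(c)$. Removing $\mathcal O$ leaves $L(m)=\prod_{i\ge2}\xi(i)^{n_i}$, which is positive. So Theorem 1.3.1 follows from Theorem 1.2.1 and the next result.

### 8.2. Non-vanishing

**8.2.1. Proposition.** *For every $\lambda\in\mathfrak a^*$, the function $\Omega_\lambda$ is not identically zero.*

*Proof.* It suffices to prove this for each local factor $\Omega_v$. We use the remark after Theorem 3.2.1. Write $J_v(\lambda,g)=\Delta_\lambda(gf_\lambda)$, where $\Delta_\lambda$ is the $H_v$-invariant functional on the principal series defined by the open orbit.

*Finite places.* Choose a compact open subgroup $K'\subset H_vB(\mathfrak o_v)$. Let $a\in A_v$ with $y=\log a$ dominant. Then $a^{-1}B(\mathfrak o_v)a\subset K_v$. So $J_v(\lambda,a)$ does not change if we average $\Delta_\lambda$ over $K'$, and it is a smooth matrix coefficient.

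By Casselman's theorem [Ca95, §4], for $y$ deep in the chamber it has the form $\sum_wd_w(\lambda)e^{\langle w\lambda-\rho,y\rangle}$. Letting $y\to\infty$ identifies $d_1$ with a positive multiple of the Gindikin–Karpelevich integral $\prod_{\alpha>0}\zeta_v(\alpha)/\zeta_v(1+\alpha)$. By $W$-invariance,
$$e^{\langle\rho,y\rangle}\,e^{y_0}\,\Omega_v(a)=\mathrm{const}\cdot\sum_w\big(e^{y+y_0}\beta_v^{-1}\big)\circ w .$$
At a real $\lambda$, the right side is an exponential polynomial in $y$ with real exponents. At $y=-y_0$ the sum equals $\beta_v(\rho)^{-1}\ne0$; this identity holds for almost all $q_v$, hence for all. So the right side cannot vanish at all deep lattice points.

*Archimedean places.* Choose $x_1\in X(F_v)$ whose stabilizer $H'$ is stable under the Cartan involution. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $\mathfrak q$ be the orthogonal complement of $\mathfrak h'$.

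Every $(K_v\cap H')$-invariant polynomial on $\mathfrak p\cap\mathfrak q$ extends to an $H'$-invariant polynomial on $\mathfrak q$. For complex $v$, this holds because $\mathfrak p\cap\mathfrak q$ is a real form of $\mathfrak q$. For real $v$, write $H'=\mathrm{SO}(Q)$ and decompose $Q=Q_+\oplus Q_-$ into definite subspaces. Then $\mathfrak q=\mathfrak{so}(Q)\oplus Q$ and $\mathfrak p\cap\mathfrak q=\mathrm{Hom}(Q_-,Q_+)\oplus Q_\pm$. The claim follows from the first fundamental theorem of invariant theory: the invariants are contractions with the two forms and with the product of the two volume forms.

The function $\Omega_{v,\lambda}$ on $X(F_v)$ is $K_v$-invariant. By analytic continuation in $\lambda$, it is an eigenfunction of all invariant differential operators, so it is real analytic. If it is non-zero, its lowest Taylor term at $x_1$ is an invariant polynomial on $\mathfrak p\cap\mathfrak q$. This polynomial is killed by the symbols of all invariant operators of positive order. By the previous paragraph, it is killed by all invariant constant coefficient operators without constant term, so it is constant.

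Hence $\Omega_{v,\lambda}\equiv0$ if and only if $\Omega_{v,\lambda}(x_1)=0$. The set $\mathcal Z$ of such $\lambda\in\mathfrak a^*_{\mathbb C}$ is therefore a $W$-stable divisor.

Every component of $\mathcal Z$ is a hyperplane on which some $\alpha$ or some $\theta+\frac12$ is an integer. Indeed, at a generic point of any other component, $\mathcal L_v$ is finite and the principal series is irreducible. The meromorphic family $\Delta_\lambda$ does not vanish along this component, since it is non-zero on the open orbit. Its leading Laurent coefficient would then be a non-zero functional killing all translates of $f_\lambda$, which is impossible.

Each such hyperplane has a $W$-conjugate which meets the closure $\overline{\mathcal C}$. The function
$$\mathcal L_v=\prod_{\Theta^+}\zeta_v(\theta+\tfrac12)\Big/\prod_{\alpha>0}\zeta_v(1+\alpha)$$
is finite and non-zero on $\overline{\mathcal C}$, so $J_v$ is holomorphic there. It is the Laplace transform of a positive measure. By Landau's theorem, it converges on $\overline{\mathcal C}$, and so it is positive there. Therefore $\mathcal Z$ is empty. ∎

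This completes the proof of Theorem 1.3.1.

**8.2.2. Example.** Let $n=7$. For the regular orbits, with blocks $(6)$ and $(7,1)$, the factor $2^k\prod\xi(i)^{n_i}$ is $2\,\xi(2)\xi(4)\xi(6)$, as in the volume formula for $\mathrm{SO}_7$. For the blocks $(4,2)$ and $(5,3)$, it is $4\,\xi(2)^3\xi(3)\xi(4)$. For the two mixed pairs, the period vanishes identically.

## 9. An exceptional example

Let $X=\mathrm{SL}_3\backslash G_2$, a quadric in the seven-dimensional representation. Here $\check G_X$ is a long root $\mathrm{SL}_2$, and $\mathfrak b$ is a line with coordinate $\theta$, the highest weight of the standard representation of $\check G_X$. The point $\rho$ is $\theta=\frac52$.

The open orbit is the complement of a smooth hyperplane section. Counting points on the quadric and on this section gives
$$J_v(\lambda,1)=\frac{\zeta_v(\theta-\frac32)\,\zeta_v(\theta+\frac12)}{\zeta_v(2\theta+1)}.$$
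Let $V$ be the sum of two standard representations, of degrees $\frac12$ and $\frac52$, and a trivial representation of degree $2$. Then (D2) and (D3) hold, with $\sum_u\beta_v^{-1}\circ u=1-q^{-3}$. The variety $\check M$ is the Whittaker induction [BZSV, §3.4] of the standard representation of $\check G_X$, so (D1) holds as well.

Both distinguished orbits are convergent, because $b<0$ on both rays. They correspond to $\theta=\frac52$ and $\theta=\frac12$. In each case $V_\lambda$ is a line, on whose non-zero points the torus $\check G_{X,\lambda}$ acts simply transitively. These points are semistable, so the proof of Proposition 7.1.1 gives $|\mathcal F_{\mathsf e}|=|Z_{\mathsf e}|$.

The regular orbit has one fixed point, with $L(m)=\xi(2)\xi(3)$. The subregular orbit has $Z_{\mathsf e}=S_3$, hence six fixed points, each with $L(m)=\xi(2)^2\xi(3)$. Dividing the two instances of (1.1) eliminates $\kappa_X$. For Langlands' subregular residual form on $G_2$ we obtain
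$$\frac1{\operatorname{Vol}[\mathrm{SL}_3]}\int_{[\mathrm{SL}_3]}\phi_{\mathsf e}(hg)\,dh=6\,\xi(2)\,\frac{\Omega_{\theta=1/2}(g)}{\Omega_\rho(1)}.$$
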